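\documentclass[11pt]{article}
\usepackage[margin=1in, centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}
\title{Large bias and the rate of convergence\\ for $2$-class groups of quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for any finite abelian $2$-group $G$, the proportion of imaginary or real quadratic fields with $|D|\leq X$ and $2\Cl(D)\cong G$ differs from the Cohen--Lenstra--Gerth prediction by $O_G((\log X)^{-1/4})$. Here $\Cl(D)$ is the $2$-part of the narrow class group. The exponent $1/4$ is best possible. Indeed, for the $4$-rank we obtain an asymptotic expansion in the powers $(\log X)^{-1/4}, (\log X)^{-3/8}, (\log X)^{-7/16},\dots$, whose first coefficient never vanishes. This bias comes from quadratic reciprocity and the prime factors of $D$ in the progression $3 \bmod 4$.
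\end{abstract}

\section{Introduction and statement of results}

For a fundamental discriminant $D$, let $\Cl(D)$ be the Sylow $2$-subgroup of the narrow class group of $\Q(\sqrt D)$, and put
$$r_k(D):=\dim_{\F}2^k\Cl(D)/2^{k+1}\Cl(D).$$
Genus theory gives $r_0(D)=\omega(D)-1$. We count the discriminants for which the $4$-rank $r_1(D)$, the $8$-rank $r_2(D)$, and so on, take prescribed values.

Gerth \cite{Gerth1, Gerth2} conjectured that $2\Cl(D)$ obeys the law which Cohen and Lenstra \cite{CL} had proposed for the odd part of the class group. Fouvry and Kl\"uners \cite{FK1, FK2} proved this for the $4$-rank. Building on a method of Heath-Brown \cite{HB}, they evaluated the mean of $2^{kr_1(D)}$ over $|D|\leq X$ with an error $O((\log X)^{-2^{-k}+\varepsilon})$, and recovered the limiting distribution from these moments. Smith \cite{Smith1} proved the whole conjecture for imaginary quadratic fields. His later theorem for general twist families \cite{Smith2} bounds the error, summed over all sequences of ranks, by
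$$\exp\left(-c\sqrt{\log\log\log X}\right).$$
For the $4$-rank alone, his approach saves a power of $\log\log X$; see also Watkins \cite{Watkins}. Rates of convergence in the corresponding random matrix models were studied by Koymans and Pagano \cite{KP1} and by Xu and Zhu \cite{XZ}. These works leave open the true size of the error for quadratic fields.

In this paper, we show that the answer is $(\log X)^{-1/4}$. This is an upper bound for every fixed sequence of ranks, and for the $4$-rank there is a secondary term of exactly this order.

Throughout, the sign $\pm$ is that of $D$. We put $\nu=0$ if $D<0$, and $\nu=1$ if $D>0$. For $\mathbf r=(r_1,\dots,r_m)$ with $r_1\geq\cdots\geq r_m\geq 0$, denote
$$N^\pm(X;\mathbf r):=\#\{0<\pm D\leq X:\ r_k(D)=r_k,\ 1\leq k\leq m\},$$
and let $N^\pm(X)=3X/\pi^2+O(\sqrt X)$ count all fundamental discriminants with $0<\pm D\leq X$. The predicted density of the $4$-rank $r$ is
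$$\alpha_r^\pm:=\frac{2^{-\nu r}}{|\mathrm{GL}_r(\F)|}\prod_{i>r+\nu}(1-2^{-i}).$$
For an odd prime $p$, let $u_p=1$ if $p\equiv 3\bmod 4$, and $u_p=0$ otherwise. Denote
\begin{equation}\label{def-C}
C(w):=\frac{\pi^2(3+w)\,2^{-(1+w)/2}}{16\,\Gamma\left(\frac{1+w}{2}\right)}\prod_{p>2}\left(1+\frac{w^{u_p}}{p}\right)\left(1-\frac1p\right)^{(1+w)/2},
\end{equation}
and, writing $\gb ab$ for the Gaussian binomial coefficient to the base $2$,
\begin{equation}\label{def-Q}
Q_j^\pm(x):=\frac{2^{(\nu+1)j}}{|\mathrm{Sp}_{2j}(\F)|}\sum_{h=0}^{2j}(-1)^h2^{\binom{2j-h}{2}}\gb{2j}{h}\prod_{i=0}^{h-1}(x-2^{i-\nu}).
\end{equation}
Thus $Q_0^\pm=1$, $Q_1^-(x)=\frac13(x^2-6x+7)$, and $Q_1^+(x)=\frac13(2x^2-9x+8)$.

We begin with the case $m=1$.

\begin{theorem}\label{thm-four}
For fixed $r\geq 0$ and $J\geq 0$, we have
$$\frac{N^\pm(X;r)}{N^\pm(X)}=\alpha_r^\pm\Bigg\{1+\sum_{j=1}^{J}\frac{C(2^{-j})\,Q_j^\pm(2^r)}{(\log X)^{(1-2^{-j})/2}}+O_{r,J}\left(\frac{1}{(\log X)^{(1-2^{-J-1})/2}}\right)\Bigg\}.$$
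In particular, with $\kappa:=C(1/2)/3>0$,
\begin{align*}
\frac{N^-(X;r)}{\alpha_r^-N^-(X)}&=1+\frac{\kappa\,(4^r-6\cdot 2^r+7)}{(\log X)^{1/4}}+O_r\left(\frac1{(\log X)^{3/8}}\right),\\
\frac{N^+(X;r)}{\alpha_r^+N^+(X)}&=1+\frac{\kappa\,(2\cdot4^r-9\cdot 2^r+8)}{(\log X)^{1/4}}+O_r\left(\frac1{(\log X)^{3/8}}\right).
\end{align*}
\end{theorem}

For the higher ranks, let $P^\pm(b\mid a)$ be the probability that a uniformly random $(a+\nu)\times a$ matrix over $\F$ has rank $a-b$.

\begin{theorem}\label{thm-all}
For fixed $\mathbf r=(r_1,\dots,r_m)$, we have
\begin{equation}\label{eq-all}
\frac{N^\pm(X;\mathbf r)}{N^\pm(X)}=\alpha_{r_1}^\pm\prod_{k=2}^mP^\pm(r_k\mid r_{k-1})+O_{\mathbf r}\left(\frac{1}{(\log X)^{1/4}}\right).
\end{equation}
\end{theorem}

\noindent\textbf{\textit{Remark 1.}} If $r_m=0$, then $\mathbf r$ determines $2\Cl(D)$, and the main term is the Cohen--Lenstra measure of this group (see \cite{FW}). Hence, for every finite abelian $2$-group $G$,
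$$\frac{\#\{0<\pm D\leq X:\ 2\Cl(D)\cong G\}}{N^\pm(X)}=\frac{\prod_{i>\nu}(1-2^{-i})}{|G|^\nu\,|\mathrm{Aut}(G)|}+O_G\left(\frac1{(\log X)^{1/4}}\right).$$

\noindent\textbf{\textit{Remark 2.}} The numbers $Q_1^\pm(2^r)$ are never zero. Summing \eqref{eq-all} over $r_2,\dots,r_m$ and comparing with Theorem \ref{thm-four}, we see that for every $m$, every $r_1$ and either sign, there is a choice of $r_2,\dots,r_m$ for which the error is not $o((\log X)^{-1/4})$.

\smallskip
\noindent\textbf{\textit{Remark 3.}} Both theorems are unconditional, and their proofs do not assume the theorems of Fouvry--Kl\"uners or Smith. The implied constants are ineffective. Unlike Smith's bound, ours is for fixed $\mathbf r$.

\subsection{Quadratic reciprocity and the primes $3 \bmod 4$}

Numerically, $\kappa\approx 0.28$. For $r=0,1,2,3$, the coefficient of $\kappa(\log X)^{-1/4}$ in Theorem \ref{thm-four} is
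$$2,\ -1,\ -1,\ 23\quad (D<0);\qquad\qquad 1,\ -2,\ 4,\ 64\quad (D>0).$$
So the $4$-ranks $1$ and $2$ are underrepresented among imaginary fields, the $4$-rank $1$ is underrepresented among real fields, and all other $4$-ranks occur in excess.

The reason is as follows. The $4$-rank is read off from the kernel of the R\'edei matrix $R$, and any two vectors in this kernel are orthogonal for the form $R+R^{\top}$. By quadratic reciprocity, the rank of this form is close to the number $t$ of primes $3\bmod 4$ dividing $D$. The chance that two vectors are orthogonal therefore exceeds $1/2$ by an amount of order $2^{-t}$, and $2^{-t}$ has mean of order $(\log X)^{-1/4}$.

Our treatment of the $4$-rank uses the character sum techniques of \cite{HB, FK2} to pass to a random matrix model, as was done with less precision by Kane \cite{Kane} and Smith \cite{Smith1}. For the higher ranks, we present $2\Cl(D)$ by a matrix built from Milnor numbers of primes, in the manner of Morishita \cite{Mori}. Summing over a cube of discriminants to produce a Frobenius symbol is Smith's idea \cite{Smith1}. Our Lemma \ref{lem-recip} is a form of the cyclic symmetry of Milnor invariants, and is related to the higher R\'edei reciprocity of Koymans and Pagano \cite{KP2}. Koymans and Smith \cite{KS} used repeated Cauchy--Schwarz inequalities to bound trilinear sums of R\'edei symbols. Theorem \ref{thm-multi} below is an estimate of this kind for Milnor numbers of any length.

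The proof of Theorem \ref{thm-all} discards $O(X(\log X)^{-1/4})$ discriminants. Essentially, these are the ones for which the left and right kernels of $R$ meet nontrivially, a degeneracy also met in the negative Pell equation \cite{KP3}. For this reason we do not obtain the secondary term when $m\geq2$.

\smallskip
\noindent\textbf{Open Problem.} Is the secondary term in \eqref{eq-all} always equal to the main term multiplied by $C(1/2)Q_1^\pm(2^{r_1})(\log X)^{-1/4}$?

\section{Lemmas and Preparations}

The letter $c$ denotes a positive constant, which may change from line to line. Fix $0<\delta\leq 1/100$, let $X$ be large, and put
$$W=(\log\log X)^{5/4},\quad y=\exp\big((\log X)^{\delta}\big),\quad Z=\exp\big((\log X)^{3/4}\big),\quad Z_1=\exp\big((\log X)^{7/8}\big).$$
Write $D=\prod_{p\mid D}p^*$ as a product of prime discriminants, so that $2^*\in\{-4,8,-8\}$. Let $t=t(D)$ be the number of negative factors. Then $D<0$ exactly when $t$ is odd. Denote
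$$S=\{p\mid D:\ p\leq y,\ p^*\neq-4\},\qquad T=\{p\mid D:\ p>y\},\qquad T'=\{p\in T:\ p\leq Z\},$$
and let $s$, $n$, $n'$ be the sizes of these sets.

\begin{lem}[\cite{Wilson}, Theorem 1.2]\label{lem-bilinear}
For $x,z\geq2$ and complex numbers $|a_h|,|b_l|\leq1$ supported on odd square-free integers,
$$\sum_{\substack{h,l>z\\ hl\leq x}}a_hb_l\left(\frac hl\right)\ll \frac{x\log x}{z^{1/4}}.$$
\end{lem}

\begin{lem}[\cite{Dave}, Chapters 14, 20 and 21]\label{lem-PNT}
Let $\chi$ be a primitive real character of conductor $q>1$, and let $\beta$ be the largest real zero of its $L$-function.

i) (Page) At most one $\chi$ with $q\leq Q$ has $\beta>1-c/\log Q$.

ii) (Siegel) We have $1-\beta\gg_\varepsilon q^{-\varepsilon}$.

iii) If $q\leq\exp(c\sqrt{\log x})$, then $\sum_{p\leq x}\chi(p)\ll x^\beta+x\exp(-c\sqrt{\log x})$.
\end{lem}

\begin{lem}[\cite{TZ}, Theorem 1.1, \cite{Stark}, Theorem 3]\label{lem-Cheb}
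Let $E\neq\Q$ be a Galois extension of $\Q$ of bounded degree and absolute discriminant $\Delta_E$, and let $\sigma$ be central in its Galois group. If $x$ exceeds a suitable fixed power of $\Delta_E$, then the number of primes $p\leq x$ with Frobenius $\sigma$ is
$$\frac{\mathrm{Li}(x)}{[E:\Q]}+O\left(x^\beta+x\exp\left(-\frac{c\log x}{\log\Delta_E}\right)+x\exp\big(-c\sqrt{\log x}\big)\right).$$
The term $x^\beta$ is present only if $\zeta_E$ has a Siegel zero $\beta$. In that case $\beta$ is a zero of the Dirichlet $L$-function of a quadratic subfield of $E$.
\end{lem}

\begin{lem}\label{lem-mean}
For fixed $0<w\leq1$ and fixed $a,b,b'>0$, we have
\begin{align}
\frac1{N^\pm(X)}\sum_{0<\pm D\leq X}w^{t}&=\frac{C(w)}{(\log X)^{(1-w)/2}}+O\left(\frac1{\sqrt{\log X}}\right),\label{eq-SD}\\
\sum_{|D|\leq X}a^sb^{n'}(b')^{n-n'}&\ll X(\log X)^{-1+a\delta+3b/4+b'/4}.\label{eq-upper}
\end{align}
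Moreover, only $O(X/\log X)$ discriminants $|D|\leq X$ have $\omega(D)>W$.
\end{lem}

\noindent\textbf{\textit{Proof.}} We apply the Selberg--Delange method with a separate weight for each progression modulo $4$, as in Meng \cite[Section 3]{Meng}. For $-1\leq w\leq1$, and including $D=1$,
$$\sum_D\frac{w^{t}}{|D|^z}=\left(1+\frac w{4^z}+\frac{1+w}{8^z}\right)\prod_{p>2}\left(1+\frac{w^{u_p}}{p^z}\right)=\zeta(z)^{\frac{1+w}2}L(z,\chi_{-4})^{\frac{1-w}2}H(z),$$
where $H$ is holomorphic and bounded for $\Re(z)\geq3/4$. By \cite[Part II, Theorem 5.2]{Tene},
$$\sum_{|D|\leq X}w^t=\frac{6X}{\pi^2}(\log X)^{(w-1)/2}\left\{C(w)+O\left(\frac1{\log X}\right)\right\}.$$
Detecting the sign of $D$ by $\frac12(1\pm(-1)^t)$ gives \eqref{eq-SD}.

For a multiplicative $f\geq0$, supported on square-free integers and bounded on primes, we have $\sum_{h\leq X}f(h)\ll \frac X{\log X}\exp(\sum_{p\leq X}f(p)/p)$ by \cite[Theorem 01]{HT}. With Mertens' theorem this gives \eqref{eq-upper}. It also gives $\sum_{|D|\leq X} 2^{\omega(D)}\ll X\log X$, and the last assertion follows. \qed

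\medskip
To pass from moments to probabilities, denote
$$(a)_k:=\prod_{i=0}^{k-1}(2^a-2^i),\qquad c_{r,k}:=\frac{2^{-r(k-r)}}{|\mathrm{GL}_r(\F)|\prod_{i=1}^{k-r}(2^i-1)}\ll 2^{-\binom{k+1}2}\quad(k\geq r).$$

\begin{lem}\label{lem-invert}
For integers $a,h\geq0$ and $K\geq r\geq 0$, we have
\begin{gather}
\Big|\mathbf 1_{a=r}-\sum_{k=r}^K(-1)^{k-r}c_{r,k}(a)_k\Big|\leq c_{r,K}(a)_K,\label{eq-Bonf}\\
\sum_{k\geq r}(-1)^{k-r}c_{r,k}2^{(h-\nu)k}=\alpha_r^\pm\prod_{i=0}^{h-1}(2^r-2^{i-\nu}).\label{eq-Euler}
\end{gather}
\end{lem}

\noindent\textbf{\textit{Proof.}} We have $c_{r,r+l}(a)_{r+l}=2^{\binom l2}\gb ar\gb{a-r}l$. If $a\leq r$, the left side of \eqref{eq-Bonf} is zero. If $a>r$, induction on $l$ shows that the sum up to $K=r+l$ equals $(-1)^l2^{\binom{l+1}2}\gb ar\gb{a-r-1}l$. These partial sums alternate in sign, so each is bounded by its last term.

By Euler's identity,
$$\Phi(\lambda):=\sum_{k\geq r}(-1)^{k-r}c_{r,k}\lambda^k=\frac{\lambda^r}{|\mathrm{GL}_r(\F)|}\prod_{i>r}(1-\lambda2^{-i}).$$
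Hence $\Phi(2^{-\nu})=\alpha_r^\pm$ and $\Phi(2\lambda)=(2^r-\lambda)\Phi(\lambda)$, which give \eqref{eq-Euler}. \qed

\section{Proof of theorems}

\subsection{Associated matrices}\label{sec-matrices}

The R\'edei matrix $R=(R_{pq})_{p,q\mid D}$ over $\F$ is defined by the Kronecker symbols $(-1)^{R_{pq}}=\left(\frac{q^*}p\right)$ for $p\neq q$, and by $R\one=0$. Here and below, $\one$ is the vector with all entries $1$. We now lift $R$ to a matrix over $\Z_2$.

Fix a value of $2^*$, and consider the $D$ which are odd or have this factor. Let $\mathcal G$ be the Galois group of the maximal pro-$2$ extension of $\Q$ unramified at all primes $p>2X$. Choose a decomposition group at each $p\leq2X$, and in it the following elements.
\begin{itemize}
\item For odd $p$, a generator $\sigma_p$ of the inertia group.
\item For $p=2$, two inertia elements $\sigma_0,\sigma_2$ which generate $\mathrm{Gal}(\Q(\zeta_8)/\Q)$, with $\sigma_0$ fixing $\sqrt{2^*}$.
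\item For every $p$, a Frobenius element $\varphi_p$ fixing $\sqrt{p^*}$.
\end{itemize}
Let $\varphi_\infty$ be a complex conjugation. No nontrivial quadratic character kills all the $\sigma_q$, so they generate $\mathcal G$. Let $\mathcal F$ be the free pro-$2$ group on letters $\tau_q$, mapped onto $\mathcal G$ by $\tau_q\mapsto\sigma_q$. Choose a lift $\widetilde\varphi_p\in\mathcal F$ of each $\varphi_p$, including $p=\infty$. The Magnus expansion $\tau_q\mapsto1+U_q$, in non-commuting variables $U_q$, defines the Milnor numbers $\mu\in\Z_2$ by
$$\widetilde\varphi_p\longmapsto 1+\sum_{l\geq1}\ \sum_{q_1,\dots,q_l}\mu(q_1,\dots,q_l;p)\,U_{q_1}\cdots U_{q_l}.$$
These choices are made once, and do not depend on $D$. Note that $\mu(q;p)$ is even exactly when $\varphi_p$ fixes $\sqrt{q^*}$. For $|D|\leq X$ and $p,q\mid D$, regard $R_{pp}$ as $0$ or $1$ and put
\begin{equation}\label{def-A}
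A_{pq}:=-\mathbf 1_{p=q}R_{pp}+\sum_{l\geq0}(-2)^l\sum_{q_1,\dots,q_l\mid D}\mu(q_1,\dots,q_l,q;p).
\end{equation}
Then $A\equiv R\bmod2$.

\begin{lem}\label{lem-present}
The rows of $A$ lie in the lattice $\Lambda\subset\Z_2^{\omega(D)}$ of vectors with coordinate sum zero, and the quotient of $\Lambda$ by their span is isomorphic to $2\Cl(D)$. If $D<0$, the span is unchanged when the row of any one odd prime is omitted.
\end{lem}

\noindent\textbf{\textit{Proof.}} The narrow Hilbert $2$-class field of $\Q(\sqrt D)$ has Galois group $\Cl(D)\rtimes\{\pm1\}$ over $\Q$, and its inertia groups at finite primes inject into $\{\pm1\}$. Thus $\sigma_q$ maps to an element $(\mathfrak c_q,-1)$ if $q\mid D$, and the other generators, including $\sigma_0$, map to $1$.

Define $\Psi:\mathcal F\to\Z_2^{\omega(D)}\rtimes\{\pm1\}$ by $\tau_q\mapsto(\mathbf e_q,-1)$ for $q\mid D$, and $\tau_q\mapsto1$ otherwise. If $(\lambda,1)$ is in the image of $\Psi$, then $\lambda\in\Lambda$. So $\mathbf e_q\mapsto\mathfrak c_q$ induces a surjection $\Lambda\to\Cl(D)$. Let $\Lambda'$ be its kernel. Since $r_0(D)$ equals the rank of $\Lambda$, we have $\Lambda'\subset2\Lambda$, and the preimage of $\Cl(D)[2]$ is $\frac12\Lambda'$.

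One computes $\Psi$ from the Magnus expansion by substituting $\left(\begin{smallmatrix}-2&\mathbf e_q\\0&0\end{smallmatrix}\right)$ for $U_q$ when $q\mid D$, and $0$ otherwise. This gives $\Psi(\widetilde\varphi_p\tau_p^{R_{pp}})=(A_p,1)$, where $A_p$ is the row of $p$. Now $\varphi_p\sigma_p^{R_{pp}}$ is a Frobenius element over $\Q(\sqrt D)$ for the ramified prime above $p$. Hence $A_p$ maps to the class of that prime. By genus theory (see \cite{Stev}), these classes generate $\Cl(D)[2]$. By Nakayama's lemma the rows span $\frac12\Lambda'$, and $\Lambda/\frac12\Lambda'\cong\Cl(D)/\Cl(D)[2]\cong2\Cl(D)$.

If $D<0$, the principal ideal $(\sqrt D)$ expresses the class of any odd ramified prime through the others, and the same argument applies to the remaining rows. \qed

\medskip
In particular, we recover R\'edei's formula $r_1(D)=\dim\ker R-1$.

\subsection{The distribution of R\'edei matrices}

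Let $\epsilon=1$ if $-4$ is one of the prime discriminants of $D$, and $\epsilon=0$ otherwise. Let $M$ be the submatrix of $R$ indexed by $S\cup T$, and let $u\in\F^{S\cup T}$ be the indicator of $p^*<0$. By quadratic reciprocity, the alternating matrix $B:=M+M^\top$ has entries $u_pu_q$ off the diagonal. Hence
\begin{equation}\label{eq-M}
M\one=\epsilon u,\qquad M^\top\one=(t+1)u,\qquad \mathrm{rank}\,B=2\lfloor(t-\epsilon)/2\rfloor.
\end{equation}

Suppose that we know the prime discriminants $p^*$ with $p\leq y$, the numbers $n'$ and $n$, and the vector $u$. Then $R$ is determined by the following \emph{free entries}:
\begin{itemize}
\item $R_{pq}$ for $p\in T$, $q\in S$;
\item one of $R_{pq}$, $R_{qp}$ for each pair of distinct $p,q\in T$;
\item $R_{2p}$ for $p\in T$, if $\epsilon=1$. Here $(-1)^{R_{2p}}=\left(\frac8p\right)$.
\end{itemize}
We write $\PP_D$ and $\EE_D$ for probability and expectation when the free entries are replaced by independent uniform bits. In this model $r_1$ means $\dim\ker R-1$.

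\begin{lem}\label{lem-equi}
Let $\mathcal A$ be a property of $R$ and the above data, invariant under relabelling the primes within $T'$ and within $T\setminus T'$. Then
$$\#\{0<\pm D\leq X:\ \mathcal A\text{ holds}\}=\sum_{0<\pm D\leq X}\PP_D(\mathcal A)+O\left(\frac X{\log X}\right).$$
\end{lem}

\noindent\textbf{\textit{Proof.}} Put $z=\exp((\log\log X)^3)$. By Lemma \ref{lem-PNT}, at most one primitive real character of conductor $q_1\leq8z^W$ has a real zero exceeding $1-(\log y)^{-1/2}$, and then $q_1\gg\log X$. We discard the $O(X/\log X)$ discriminants with $q_1\mid8D$ or $\omega(D)>W$. The first condition involves only primes below $y$.

Fix the $2$-part of $D$, the numbers $s,n',n$, the number of prime factors below $z$, and the vector $u$. List the primes of $S$ in increasing order, and sum over all orderings of $T'$ and of $T\setminus T'$. This counts each $D$ exactly $n'!(n-n')!$ times as $u$ varies. Expand $\mathbf 1_{\mathcal A}-\PP_D(\mathcal A)$ in characters of the free entries. The trivial character does not occur. The coefficients have modulus at most $1$ and depend only on the primes below $y$. In all, there are $\exp(O(W^2))$ character sums to estimate.

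Suppose first that the character involves a symbol between two primes exceeding $z$. At least one of them lies in $T$. Fix all the other primes, and let $h$ be their product. Apart from this symbol and the condition $|D|\leq X$, each factor depends on at most one of the two primes. By Lemma \ref{lem-bilinear}, the sum over them is $\ll X(\log X)/(hz^{1/4})$.

Otherwise, the character depends on some $p\in T$ through $\chi(p)$, where $\chi$ is a non-empty product of the characters $\left(\frac{q^*}\cdot\right)$ with $q\in S$, $q\leq z$, and of $\left(\frac8\cdot\right)$ if $\epsilon=1$. Detecting $u_p$ leads to $\chi$ and $\chi\chi_{-4}$. Both are non-principal, and their conductors divide $8D$ and are at most $8z^W$. With the other primes fixed, $p$ runs over a subinterval of $(y,X/h]$ with at most $W$ primes removed. By Lemma \ref{lem-PNT}, the sum over $p$ is $\ll X/(hz)$.

The sum of $1/h$ over the fixed primes is at most $(2\log\log X)^W$. So the total is at most $Xz^{-1/4}\exp(O(W^2))\ll X/\log X$. \qed

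\medskip
We next compute in the model, assuming $n\geq1$. Let $V=\F^{S\cup T}/\langle\one\rangle$, of dimension $d=s+n-1$. Let $V_0\subset V$ be the $s$-dimensional subspace of vectors constant on $T$. We have
$$M=M_0+Y,\qquad M^\top=M_0^\top+Y,$$
where $M_0$ is fixed, and $Y$ is uniform in the space of symmetric matrices with $Y\one=0$ and $Y_{pq}=0$ for distinct $p,q\in S$. This space contains every symmetric form on $V$ which vanishes on $V_0\times V_0$.

Let $v_1,\dots,v_k$ be independent in $V$, and suppose that their span $V_1$ meets $V_0$ in dimension $j$. In a basis adapted to both subspaces, the restriction of a symmetric form to $V\times V_1$ consists of $kd-\binom k2$ independent entries, of which at most $js$ belong to $V_0\times V_0$. Therefore, for any vectors $b_1,\dots,b_k$,
\begin{equation}\label{eq-prob}
\PP_D(Yv_i=b_i,\ 1\leq i\leq k)\leq 2^{-kd+\binom k2+js}.
\end{equation}
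If $j=0$, equality holds provided $\one\cdot b_i=0$ and $v_i\cdot b_l=v_l\cdot b_i$ for all $i,l$. These conditions are necessary for the event to occur, whatever $j$ is.

\begin{lem}\label{lem-model}
For fixed $r,J\geq0$ and all $D$, we have
$$\PP_D(r_1=r)=\alpha_r^\pm\sum_{j=0}^JQ_j^\pm(2^r)2^{-jt}+O_{r,J}\left(2^{-(J+1)t}+(n+1)2^{s-n}\right).$$
\end{lem}

\noindent\textbf{\textit{Proof.}} We may assume that $t\geq2$ and $n-s>r$. If $\epsilon=1$, let $\ell=(R_{2q})_{q\in S\cup T}$. If $\epsilon=0$, let $\ell$ be an auxiliary random vector, uniform among those supported on $T$ with $\ell\cdot\one=1$. In both cases $\ell$ is independent of $M$, its law is invariant under translation by linear forms on $V/V_0$, and
$$\ker R/\langle\one\rangle\cong\mathcal K:=\{v\in\F^{S\cup T}:\ Mv=0,\ \ell\cdot v=0\}.$$
Since $u\neq0$, we see from \eqref{eq-M} that $\one\notin\mathcal K$. Thus $(r_1)_k$ counts the $k$-tuples in $\mathcal K$ which are independent in $V$.

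Call a tuple $(v_1,\dots,v_k)$ in $\F^{S\cup T}$ \emph{admissible} if $(t+1)u\cdot v_i=0$ and $v_i^\top Bv_l=0$ for all $i,l$. These are the conditions following \eqref{eq-prob}, for $b_i=M_0v_i$. Say that a tuple has \emph{type} $j$ if its image in $V/V_0$ has rank $k-j$. Among all $2^{k(d+1)}$ tuples, the proportion of type $j$ is at most $\gb kj2^{-j(n-1)}\ll2^{j(k-j-n+1)}$.

By \eqref{eq-prob}, a tuple of type $j$ which is independent in $V$ lies in $\mathcal K$ with probability at most $2^{-k(d+1)+\binom k2+j(s+1)}$. Equality holds for admissible tuples of type $0$, and the probability is zero for inadmissible tuples. Let $\rho_k$ be the proportion of admissible tuples. Then, for $k\leq n-s$,
\begin{equation}\label{eq-moment}
\EE_D\,(r_1)_k=2^{\binom k2}\Big\{\rho_k+O\Big(\sum_{j\geq1}2^{j(k+s-n+2-j)}\Big)\Big\}=2^{\binom k2}\rho_k+O\left(2^{\binom{k+1}2+s-n}\right).
\end{equation}

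If $t$ is odd, the linear condition is empty and $B$ has rank $t-1$. If $t$ is even, the vectors must lie in the hyperplane $u^\perp$, on which $B$ has rank $t-2$. Detect orthogonality by averaging $(-1)^{\sum_{i<l}a_{il}v_i^\top Bv_l}$ over all alternating $k\times k$ matrices $(a_{il})$. If this matrix has rank $2j$, a change of variables turns the exponent into $\sum_{i\leq j}v_{2i-1}^\top Bv_{2i}$. The mean over the $v_i$ is then $w^j$, where $w=2^{1+\nu-t}\leq1$. There are $(k)_{2j}/|\mathrm{Sp}_{2j}(\F)|$ such matrices, so
\begin{equation}\label{eq-rho}
2^{\binom k2}\rho_k=2^{-\nu k}\sum_{j\geq0}\frac{(k)_{2j}}{|\mathrm{Sp}_{2j}(\F)|}w^j.
\end{equation}

Now take expectations in \eqref{eq-Bonf} with $K=n-s$. Since $c_{r,k}2^{\binom k2}\ll2^{-k}$, we get from \eqref{eq-moment} and \eqref{eq-rho} that
$$\PP_D(r_1=r)=\sum_{j\geq0}\frac{w^j}{|\mathrm{Sp}_{2j}(\F)|}\sum_{k\geq r}(-1)^{k-r}c_{r,k}2^{-\nu k}(k)_{2j}+O\left((n+1)2^{s-n}\right).$$
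The double series converges absolutely at $w=1$, so the terms with $j>J$ contribute $O(w^{J+1})$. For the others, insert $(k)_{2j}=\sum_h(-1)^h2^{\binom{2j-h}2}\gb{2j}h2^{hk}$ and use \eqref{eq-Euler} and \eqref{def-Q}. \qed

\medskip
Let $\mathbf b$ be the indicator vector of $S\cup T$ if $D<0$, and let $\mathbf b=0$ if $D>0$. By \eqref{eq-M} and $R\one=0$, we have $\mathbf b^\top R=0$.

\begin{defn}\label{defn-generic}
We say that $D$ is generic if, whenever $x^\top R=0$, $Rv=0$, and $x+v$ is constant on $T'$, we have $x\in\{0,\mathbf b\}$ and $v\in\{0,\one\}$.
\end{defn}

\begin{lem}\label{lem-generic}
All but $O(X(\log X)^{-1/4})$ discriminants $|D|\leq X$ are generic.
\end{lem}

\noindent\textbf{\textit{Proof.}} By Lemma \ref{lem-mean}, the sums of $2^{-t}$ and of $4^s2^{-n'}$ over $|D|\leq X$ are $O(X(\log X)^{-1/4})$ and $O(X(\log X)^{-3/8+4\delta})$. So by Lemma \ref{lem-equi} it is enough to prove that
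$$\PP_D(\text{not generic})\ll2^{-t}+4^s2^{-n'}.$$
We may assume that $t\geq2$ and $n'\geq1$. Let $(x,v)$ violate Definition \ref{defn-generic}, and let $x',v'$ be the restrictions to $S\cup T$. If $\epsilon=1$, let $x_0,v_0$ be the coordinates at the prime $2$, and condition on $\ell=(R_{2q})_q$. If $\epsilon=0$, put $x_0=v_0=0$. Then
\begin{equation}\label{eq-kernels}
Mv'=v_0u,\qquad M^\top x'=x_0\ell.
\end{equation}
For given $(x,v)$ these equations prescribe $Yv'$ and $Yx'$. We apply \eqref{eq-prob} and the union bound, according to the span of $x'$ and $v'$ in $V$.

i) The span has dimension $2$. There are $O(2^{2d-n'})$ pairs with $x+v$ constant on $T'$, each of probability $O(2^{2s-2d})$. They contribute $O(4^s2^{-n'})$.

ii) The span is a line of vectors constant on $T'$. There are $O(2^{d-n'})$ pairs, each of probability at most $2^{s-d}$.

iii) The span is any other line. Then $x'=v'$ in $V$, and this vector is not in $V_0$. By \eqref{eq-M} and \eqref{eq-kernels}, $Bv'$ has $O(1)$ possible values. So there are $O(2^{d-t})$ pairs, each of probability at most $2^{-d}$.

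iv) The span is zero. Then $x',v'\in\{0,\one\}$. Since $u\neq0$, \eqref{eq-M} and \eqref{eq-kernels} force $v\in\{0,\one\}$. They also force $x\in\{0,\mathbf b\}$, unless $x_0=1$ and $\ell\in\{0,u\}$. The last event has probability $O(2^{-n})$. \qed

\subsection{A Multilinear Estimate}

Fix $k\geq2$. In this subsection all constants may depend on $k$. Let $I_0$ be a set of $k$ indices, and let $I_1=I_0\cup\{\ast\}$. For $i\in I_1$, let $\mathcal X_i$ be the set of primes in $(Y_i,2Y_i]$, where
$$y\leq Y_i\leq Z\quad(i\in I_0),\qquad Z_1\leq Y_\ast\leq X.$$
Given a matrix $\Xi$ over $\F$ indexed by $I_1$, define a function on $\prod_{i\in I_1}\mathcal X_i$ by
\begin{equation}\label{def-g}
g(\mathbf x):=\sum_{(w_1,\dots,w_{k+1})}\Xi_{w_{k+1}w_k}\,\mu(x_{w_1},\dots,x_{w_k};x_{w_{k+1}})\bmod2,
\end{equation}
where the sum is over all orderings of $I_1$. Denote
\begin{equation}\label{def-Omega}
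\Omega:=\Xi+\Xi^\top,\qquad \Omega'_{ab}:=\Omega_{ab}+\Omega_{a\ast}+\Omega_{b\ast}.
\end{equation}
We write $\EE$ for an average over a finite set.

\begin{theorem}\label{thm-multi}
If $k=2$, suppose that $\Omega'_{ab}=1$, where $I_0=\{a,b\}$. If $k\geq3$, suppose that $\Omega'_{ah}\neq\Omega'_{bh}$ for some distinct $a,b,h\in I_0$. Let $f_i$ $(i\in I_1)$ be complex functions of $\mathbf x$ such that $|f_i|\leq1$ and $f_i$ does not depend on $x_i$. Then
$$\EE_{\mathbf x}\,(-1)^{g(\mathbf x)}\prod_{i\in I_1}f_i(\mathbf x)\ll y^{-c}.$$
\end{theorem}

We need some terminology. For $I\subset I_1$, an \emph{$I$-cube} consists of an ordered pair $(x_i,x_i')\in\mathcal X_i^2$ at each position $i\in I$, and a single prime $x_i\in\mathcal X_i$ at each position $i\notin I$. Let $\partial_Ig$ be the sum of $g$ over the $2^{|I|}$ vertices of the cube. A \emph{word} is a non-empty sequence $w=(w_1,\dots,w_l)$ of distinct indices. For a word in $I$, denote
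$$\theta_w(p):=\sum_{q_1\in\{x_{w_1},x'_{w_1}\}}\cdots\sum_{q_l\in\{x_{w_l},x'_{w_l}\}}\mu(q_1,\dots,q_l;p)\bmod2,$$
where each of the sums has two terms. The cube is \emph{good} if $\theta_w(p)=0$ whenever $w$ is a word in $I$ of length at most $k-1$, and $p$ is either $\infty$ or a prime of the cube at a position not occurring in $w$. It is \emph{proper} if all its primes are distinct. Improper cubes form a proportion $O(y^{-1/2})$.

For any $\F$-valued function $g$ of $\mathbf x$, put
$$\mathcal S_I(g):=\sup\Big|\EE\ \mathbf 1_{\mathrm{good}}\,(-1)^{\partial_Ig}\prod_{i\notin I}f_i\Big|.$$
The average is over $I$-cubes. The supremum is over functions $f_i$ of the cube such that $|f_i|\leq1$ and $f_i$ does not depend on $x_i$. Theorem \ref{thm-multi} asserts that $\mathcal S_\emptyset(g)\ll y^{-c}$.

\begin{lem}\label{lem-CS}
If $j\notin I$, then $\mathcal S_I(g)^2\ll\mathcal S_{I\cup\{j\}}(g)$.
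\end{lem}

\noindent\textbf{\textit{Proof.}} Write $\mathbf 1_{\mathrm{good}}=\beta\beta'$, where $\beta'$ is the indicator of the conditions with $p=x_j$, and $\beta$ does not depend on $x_j$. An $(I\cup\{j\})$-cube is good when $\beta=\beta'(x_j)=\beta'(x_j')=1$ and the conditions for the words containing $j$ hold. Each of the latter has the form $\psi(x_j)=\psi(x_j')$, for an $\F$-valued function $\psi$ determined by the other positions. Colour $x_j$ by the values of these $O(1)$ functions. By the Cauchy--Schwarz inequality, the square of the modulus of the average defining $\mathcal S_I(g)$ is
$$\ll\EE\ \beta\sum_{\text{colours }\mathcal C}\Big|\EE_{x_j}\mathbf 1_{x_j\in\mathcal C}\,\beta'\,(-1)^{\partial_Ig}\prod_{i\notin I\cup\{j\}}f_i\Big|^2,$$
where the outer average is over the positions other than $j$. Expanding the square gives one of the averages defining $\mathcal S_{I\cup\{j\}}(g)$. \qed

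\medskip
Let $\mathcal R_I$ be the free $\F$-algebra on letters $U_i$ $(i\in I)$, modulo the monomials with a repeated letter. For a proper $I$-cube, define $\theta:\mathcal F\to\mathcal R_I^\times$ by sending $\tau_{x_i}$ and $\tau_{x_i'}$ to $1+U_i$ for $i\in I$, and all other generators to $1$. The coefficient of $U_{w_1}\cdots U_{w_l}$ in $\theta(\widetilde\varphi_p)$ is $\theta_w(p)$.

\begin{lem}\label{lem-recip}
i) For a good proper $I_0$-cube, $\theta$ factors through $\mathcal G$. The resulting representation is unramified at every finite prime other than the $x_i,x_i'$ with $i\in I_0$.

ii) For a good proper $I_1$-cube and an ordering $(w_1,\dots,w_{k+1})$ of $I_1$, the value modulo $2$ of $\partial_{I_1}\mu(x_{w_1},\dots,x_{w_k};x_{w_{k+1}})$ is unchanged by a cyclic permutation of the ordering.
\end{lem}

\noindent\textbf{\textit{Proof.}} Let $I$ be $I_0$ or $I_1$, and let $w$ be a word in $I$ of length $l$. Send $U_{w_a}$ to the elementary matrix $E_{a,a+1}$ for $1\leq a\leq l$, and the other letters to $0$. Composing with $\theta$ gives a homomorphism $\rho_w$ from $\mathcal F$ to the upper unitriangular matrices of size $l+1$ over $\F$. Its entries above the diagonal are the coefficients of $\theta$ at the consecutive subwords of $w$. We show by induction that, for $l\leq k$, $\rho_w$ factors through $\mathcal G$ and is unramified away from $\infty$ and the $2l$ primes at the positions of $w$. This will prove i).

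For $l=1$, $\rho_w$ is the quadratic character ramified at the two primes. Let $2\leq l\leq k+1$. By induction, the reduction $\overline\rho$ of $\rho_w$ modulo the centre $\{1,1+E_{1,l+1}\}$ is a Galois representation with the stated ramification. The obstruction to lifting $\overline\rho$ lies in $H^2(\Q,\F)=\mathrm{Br}(\Q)[2]$. We compute its local invariants.

At a finite prime where $\overline\rho$ is unramified, the invariant is zero. It is also zero at $\infty$. Indeed, as the cube is good, the nonzero entries of $\rho_w(\widetilde\varphi_\infty)-1$ are at distance at least $k$ from the diagonal. Since $2k>l$, we get $\rho_w(\widetilde\varphi_\infty)^2=1$.

Let $p$ be a prime at the position $w_a$. The maximal pro-$2$ Galois group of $\Q_p$ has the single relation $\varphi_p\sigma_p\varphi_p^{-1}=\sigma_p^p$. Since $\rho_w(\tau_p)=1+E_{a,a+1}$ has order $2$, the invariant is the commutator of this matrix with $\rho_w(\widetilde\varphi_p)$. In other words, it is the corner entry of
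$$\rho_w(\widetilde\varphi_p)E_{a,a+1}-E_{a,a+1}\rho_w(\widetilde\varphi_p).$$
This entry is $\theta_{(w_2,\dots,w_l)}(p)$ if $a=1$, it is $\theta_{(w_1,\dots,w_{l-1})}(p)$ if $a=l$, and it is $0$ otherwise.

If $l\leq k$, all the invariants vanish because the cube is good. By the Hasse principle for the Brauer group, $\overline\rho$ lifts to a Galois representation $\rho'$. At a finite prime where $\overline\rho$ is unramified, $\rho'$ is locally an unramified lift times a quadratic character. Quadratic characters of $\Q$ can have arbitrary prescribed ramification at finitely many primes. So, after a twist, $\rho'$ is unramified away from $\infty$ and the $2l$ primes, and $\rho'(\sigma_p)=\rho_w(\tau_p)$ at each of these primes. Then $\rho'$ factors through $\mathcal G$ and agrees with $\rho_w$ on all generators. This completes the induction.

If $l=k+1$, the sum of the local invariants is zero. This says that
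$$\partial_{I_1}\mu(x_{w_2},\dots,x_{w_{k+1}};x_{w_1})\equiv\partial_{I_1}\mu(x_{w_1},\dots,x_{w_k};x_{w_{k+1}})\bmod2,$$
which is ii). \qed

\medskip
\noindent\textbf{\textit{Proof of Theorem \ref{thm-multi}.}} We first move $x_\ast$ into the last place of every Milnor number. For an ordering $w$ of $I_0$, denote
$$\gamma_w:=\Xi_{w_1\ast}+\Xi_{w_2w_1}+\cdots+\Xi_{w_kw_{k-1}}+\Xi_{\ast w_k},$$
and put $g'(\mathbf x):=\sum_w\gamma_w\,\mu(x_{w_1},\dots,x_{w_k};x_\ast)\bmod 2$. By Lemma \ref{lem-recip} ii), $\partial_{I_1}g=\partial_{I_1}g'$ on good proper $I_1$-cubes.

Moreover, $\mathcal S_{I_1}(g')\leq\mathcal S_\emptyset(g')$. To see this, fix all the $x_i'$. Each condition for goodness involves at most $k$ positions, and each vertex other than $\mathbf x$ omits some $x_i$. So all these factors can be put into the $f_i$. Applying Lemma \ref{lem-CS} repeatedly, we get
\begin{equation}\label{eq-chain}
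\mathcal S_\emptyset(g)^{2^{k+1}}\ll\mathcal S_\emptyset(g')+y^{-1/2},\qquad \mathcal S_\emptyset(g')^{2^k}\ll\mathcal S_{I_0}(g').
\end{equation}

It remains to bound $\mathcal S_{I_0}(g')$. Fix pairs $(x_i,x_i')$, $i\in I_0$, which belong to some good proper $I_0$-cube. By Lemma \ref{lem-recip} i), $\theta$ cuts out a Galois extension $E/\Q$ with group $\Gamma=\langle1+U_i:i\in I_0\rangle$. Its degree is bounded and it is tamely ramified, so $\log\Delta_E\ll\log Z$. Let $\Gamma_k$ be the subgroup of elements of $\Gamma$ of the form $1+\sum_w z_wU_{w_1}\cdots U_{w_k}$, with only words of length $k$. It is central, and $\gamma:=\sum_w\gamma_wz_w$ is a homomorphism $\Gamma_k\to\F$. The cube is good exactly when the Frobenius of $x_\ast$ lies in $\Gamma_k$, and $f_\ast$ does not depend on $x_\ast$. Thus we have to estimate
\begin{equation}\label{eq-Frob}
\sum_{\sigma\in\Gamma_k}(-1)^{\gamma(\sigma)}\,\frac{\#\{p\in\mathcal X_\ast:\ p\text{ has Frobenius }\sigma\}}{|\mathcal X_\ast|}.
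\end{equation}

We claim that $\gamma\neq0$. List $I_0$ as $a,b,h_1,\dots,h_{k-2}$, with $h_{k-2}=h$ if $k\geq3$. The iterated commutator of the corresponding generators of $\Gamma$ is
$$\sigma^\circ=1+[\cdots[[U_a,U_b],U_{h_1}],\dots,U_{h_{k-2}}]\in\Gamma_k.$$
Its words are obtained from $ab$ or $ba$ by attaching $h_1,\dots,h_{k-2}$ in turn at either end. Pair each word with its reverse. The two values of $\gamma_w$ add up to the sum of $\Omega$ over the edges of the cycle $(\ast,w_1,\dots,w_k)$. For $H\subset\{h_1,\dots,h_{k-2}\}$, let $\Omega(a,H)$ be the sum of $\Omega$ along the path from $a$ through the elements of $H$, in order, to $\ast$. Then
$$\gamma(\sigma^\circ)=\sum_H\big(\Omega_{ab}+\Omega(a,H)+\Omega(b,H^c)\big)=2^{k-2}\Omega_{ab}+\sum_H\big(\Omega(a,H)+\Omega(b,H)\big).$$
For $k=2$ this is $\Omega'_{ab}=1$. For $k\geq3$, the two paths in the last sum differ only in their first edge, and $h_i$ is the first element of exactly $2^{k-2-i}$ sets $H$. Only $H=\emptyset$ and $H=\{h\}$ survive modulo $2$. Hence
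$$\gamma(\sigma^\circ)=\Omega_{a\ast}+\Omega_{b\ast}+\Omega_{ah}+\Omega_{bh}=\Omega'_{ah}+\Omega'_{bh}=1,$$
and the claim follows.

Therefore the main terms from Lemma \ref{lem-Cheb} cancel in \eqref{eq-Frob}. By Lemma \ref{lem-PNT} i), at most one primitive real character of conductor at most $(2Z)^{2k}$ has a real zero exceeding $1-c/\log Z$. If it belongs to a subfield of $E$, then its conductor is a product of some of the $2k$ primes $x_i,x_i'$. This happens for a proportion $O(y^{-1/2})$ of all choices of the pairs. For the other choices, since $\log Y_\ast/\log Z\geq(\log X)^{1/8}$, Lemma \ref{lem-Cheb} shows that \eqref{eq-Frob} is $\ll\exp(-c(\log X)^{1/8})\ll y^{-1}$. So $\mathcal S_{I_0}(g')\ll y^{-1/2}$, and the theorem follows from \eqref{eq-chain}. \qed

\subsection{Proof of Theorems \ref{thm-four} and \ref{thm-all}}

\noindent\textbf{\textit{Proof of Theorem \ref{thm-four}.}} Choose $\delta$ with $3\delta<2^{-J-2}$. Apply Lemma \ref{lem-equi} to the property $r_1=r$, and insert Lemma \ref{lem-model}. Since $(n+1)2^{-n}\ll(\frac12+\delta)^n$, \eqref{eq-upper} gives
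$$\sum_{|D|\leq X}(n+1)2^{s-n}\ll X(\log X)^{-1/2+3\delta}.$$
The sums of $2^{-jt}$ for $1\leq j\leq J+1$ are evaluated by \eqref{eq-SD}, and the theorem follows. \qed

\medskip
\noindent\textbf{\textit{Proof of Theorem \ref{thm-all}.}} Take $\delta=1/100$. Let $\mathcal D$ be the set of generic $D$ with $0<\pm D\leq X$ which have a prime factor exceeding $Z_1$ and satisfy
$$r_1(D)=r_1,\qquad\omega(D)\leq W,\qquad n'\geq2r_1+m+2.$$
A discriminant with at most $W$ prime factors, all at most $Z_1$, has size $X^{o(1)}$. By \eqref{eq-upper}, the condition on $n'$ fails for $O(X(\log X)^{-1/3})$ discriminants. So Lemmas \ref{lem-mean} and \ref{lem-generic} show that $\mathcal D$ omits $O(X(\log X)^{-1/4})$ of the discriminants counted by $N^\pm(X;r_1)$. By Theorem \ref{thm-four},
$$|\mathcal D|=\alpha_{r_1}^\pm N^\pm(X)+O\left(X(\log X)^{-1/4}\right).$$
Let $\mathcal D_k$ be the set of $D\in\mathcal D$ with $r_i(D)=r_i$ for all $i\leq k$. It suffices to prove that, for $2\leq k\leq m$,
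\begin{equation}\label{eq-step}
|\mathcal D_k|=P^\pm(r_k\mid r_{k-1})\,|\mathcal D_{k-1}|+O(X/\log X).
\end{equation}

Index the prime factors of $D$ by their positions in increasing order, and let $\ast$ be the last position. Divide $\mathcal D_{k-1}$ into classes according to the $2$-part of $D$, the numbers $s,n',n$, the vector $u$, and the matrix $A\bmod2^{k-1}$. There are $\exp(O(W^2))$ classes. These data determine $R$, genericity, and the ranks $r_1(D),\dots,r_{k-1}(D)$. So a class consists of all $|D|\leq X$ with the given data and with largest prime factor exceeding $Z_1$. We fix a class.

Let $A'$ be obtained from $A$ by deleting the column $\ast$, and also the row $\ast$ if $D<0$. By Lemma \ref{lem-present}, $A'$ is a relation matrix for $2\Cl(D)$, with $\nu$ more rows than columns. Put $A'\bmod2^{k-1}$ into Smith normal form. This gives invertible matrices $P_1,P_2$ over $\Z_2$, depending only on the class, such that
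$$P_1A'P_2=\begin{pmatrix}\Delta+2^{k-1}N_1&2^{k-1}N_2\\2^{k-1}N_3&2^{k-1}N\end{pmatrix}.$$
Here $\Delta$ is diagonal with entries dividing $2^{k-2}$, and $N=N(D)$ has size $(r_{k-1}+\nu)\times r_{k-1}$. Eliminating the off-diagonal blocks changes the last block by a multiple of $2^k$. Hence
$$r_k(D)=r_{k-1}-\mathrm{rank}(N\bmod2).$$
Since $\exp(O(W^2))=y^{o(1)}$, \eqref{eq-step} will follow once we show that every nontrivial character of $N\bmod2$ has sum $O(Xy^{-c})$ over the class.

Such a character has the form
\begin{equation}\label{eq-char}
\exp\Big(\frac{2\pi i}{2^k}\sum_{a,b}\widetilde\Xi_{ab}A_{ab}\Big),
\end{equation}
where $\widetilde\Xi$ is built from the last rows of $P_1$ and the last columns of $P_2$, extended by zero at the deleted positions. Modulo $2$, these rows and columns are independent vectors in the left and right kernels of $A'$. As $R\one=0$ and $\mathbf b^\top R=0$, their extensions lie in the left and right kernels of $R$. Thus
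$$\Xi:=\widetilde\Xi\bmod2=\sum_{l=1}^\rho \xi_lv_l^\top,\qquad1\leq\rho\leq r_1,$$
where the $\xi_l$ are independent with $\xi_l^\top R=0$, and the $v_l$ are independent with $Rv_l=0$. The $v_l$ vanish at $\ast$, and so do the $\xi_l$ if $D<0$.

For a vector $v$, write $\overline v=(v_a+v_\ast)_{a\in T'}$. Since $D$ is generic, the $2\rho$ vectors $\overline\xi_l,\overline v_l$ are linearly independent. The matrix $\Omega'$ of \eqref{def-Omega}, taken on $T'$, equals
$$\sum_{l=1}^\rho\big(\overline\xi_l\,\overline v_l^{\,\top}+\overline v_l\,\overline\xi_l^{\,\top}\big),$$
and so has rank $2\rho$. Its off-diagonal entries are therefore not all $0$. They are not all $1$ either, since then the rank would be at least $n'-1>2\rho$. Hence there are distinct positions $a,b,h\in T'$ with $\Omega'_{ah}=1$ and $\Omega'_{bh}=0$. If $k=2$, take $I_0=\{a,h\}$. If $k\geq3$, let $I_0$ be any set of $k$ positions in $T'$ containing $a,b,h$. The restriction of $\Xi$ to $I_1=I_0\cup\{\ast\}$ then satisfies the hypothesis of Theorem \ref{thm-multi}.

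We now sum \eqref{eq-char} over the class. We keep the condition on $R$, and detect the condition on $A\bmod2^{k-1}$ by an average of additive characters. This alters $\widetilde\Xi$ by even matrices, and so leaves $\Xi$ unchanged. Fix the primes at the positions outside $I_1$, and let $D_1$ be the product of their prime discriminants. Call the remaining primes $x_i$ $(i\in I_1)$. They satisfy $\prod x_i\leq x:=X/|D_1|$.

Insert \eqref{def-A} into \eqref{eq-char}. The terms with $l\geq k$ disappear, and the $R_{pp}$ are constant. A term which involves all $k+1$ variables has $l=k-1$ and contains each variable once. Together these terms give $(-1)^{g(\mathbf x)}$, with $g$ as in \eqref{def-g}. Every other term omits a variable. The conditions on the ranges, the order, the signs and the off-diagonal entries of $R$ involve at most two variables each, and $k+1\geq3$. So the sum has the form
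\begin{equation}\label{eq-hyper}
\sum_{\prod x_i\leq x}(-1)^{g(\mathbf x)}\prod_{i\in I_1}f_i(\mathbf x),
\end{equation}
with $f_i$ as in Theorem \ref{thm-multi}, $y<x_i\leq Z$ for $i\in I_0$, and $Z_1<x_\ast\leq X$.

Let $c_0\leq1$ be an admissible exponent in Theorem \ref{thm-multi}, and put $\eta=y^{-c_0/(2k+4)}$. Split the range of each variable into intervals $(Y_i,(1+\eta)Y_i]$. This gives $O(y^{c_0/2})$ boxes. The indicator of a box can be put into the $f_i$, so a box lying inside the region $\prod x_i\leq x$ contributes $O(xy^{-c_0})$. In the other boxes, any admissible product lies in $(x(1+\eta)^{-k-1},x]$. We may assume $x\geq y$, so these boxes contribute $O(\eta x)$ in total.

Thus \eqref{eq-hyper} is $O(Xy^{-c}/|D_1|)$. Summing over $D_1$ costs a factor $O(\log X)$. This proves \eqref{eq-step}, and Theorem \ref{thm-all} follows. \qed

{\footnotesize
\begin{thebibliography}{99}

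\bibitem{CL} H. Cohen, H. W. Lenstra, Jr., Heuristics on class groups of number fields, in: Number Theory (Noordwijkerhout 1983), Lecture Notes in Math. 1068, Springer, 1984, 33--62.

\bibitem{Dave} H. Davenport, Multiplicative Number Theory, 3rd ed., Springer, 2000.

\bibitem{FK1} \'E. Fouvry, J. Kl\"uners, Cohen--Lenstra heuristics of quadratic number fields, in: Algorithmic Number Theory, Lecture Notes in Comput. Sci. 4076, Springer, 2006, 40--55.

\bibitem{FK2} \'E. Fouvry, J. Kl\"uners, On the 4-rank of class groups of quadratic number fields, Invent. Math. 167 (2007), 455--513.

\bibitem{FW} E. Friedman, L. C. Washington, On the distribution of divisor class groups of curves over a finite field, in: Th\'eorie des nombres (Quebec, 1987), de Gruyter, 1989, 227--239.

\bibitem{Gerth1} F. Gerth III, The 4-class ranks of quadratic fields, Invent. Math. 77 (1984), 489--515.

\bibitem{Gerth2} F. Gerth III, Extension of conjectures of Cohen and Lenstra, Exposition. Math. 5 (1987), 181--184.

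\bibitem{HT} R. R. Hall, G. Tenenbaum, Divisors, Cambridge University Press, 1988.

\bibitem{HB} D. R. Heath-Brown, The size of Selmer groups for the congruent number problem, II, Invent. Math. 118 (1994), 331--370.

\bibitem{Kane} D. M. Kane, On the ranks of the 2-Selmer groups of twists of a given elliptic curve, Algebra Number Theory 7 (2013), 1253--1279.

\bibitem{KP1} P. Koymans, C. Pagano, Effective convergence of coranks of random R\'edei matrices, arXiv:2005.12899.

\bibitem{KP2} P. Koymans, C. Pagano, Higher R\'edei reciprocity and integral points on conics, preprint, 2020.

\bibitem{KP3} P. Koymans, C. Pagano, On Stevenhagen's conjecture, arXiv:2201.13424.

\bibitem{KS} P. Koymans, A. Smith, Sums of rational cubes and the 3-Selmer group, preprint, 2024.

\bibitem{Meng} X. Meng, Large bias for integers with prime factors in arithmetic progressions, Mathematika 64 (2018), 237--252.

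\bibitem{Mori} M. Morishita, Knots and Primes: An Introduction to Arithmetic Topology, Springer, 2012.

\bibitem{Smith1} A. Smith, $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture, arXiv:1702.02325.

\bibitem{Smith2} A. Smith, The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II, arXiv:2207.05674, arXiv:2207.05143.

\bibitem{Stark} H. M. Stark, Some effective cases of the Brauer--Siegel theorem, Invent. Math. 23 (1974), 135--152.

\bibitem{Stev} P. Stevenhagen, Redei reciprocity, governing fields and negative Pell, Math. Proc. Cambridge Philos. Soc. 172 (2022), 627--654.

\bibitem{Tene} G. Tenenbaum, Introduction to Analytic and Probabilistic Number Theory, 3rd ed., American Mathematical Society, 2015.

\bibitem{TZ} J. Thorner, A. Zaman, A unified and improved Chebotarev density theorem, Algebra Number Theory 13 (2019), 1039--1068.

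\bibitem{Watkins} M. Watkins, Distribution of the 2-Selmer rank under twisting, Publ. Math. Besan\c con (2022), 59--133.

\bibitem{Wilson} C. Wilson, General bilinear forms in the Jacobi symbol over hyperbolic regions, arXiv:2208.14909.

\bibitem{XZ} Y. Xu, X. Zhu, The error term in the Cohen--Lenstra heuristic via the random matrix approach, Sci. China Math.

\end{thebibliography}
}
\end{document}
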